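\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{remark}[thm]{Remark}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\def\step#1#2{\par\smallskip\noindent{\underline{\it Step~#1.}}\emph{ #2}\\}
\def\eps{\varepsilon}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\DD{\mathbb D}
\def\B{\mathcal B}
\def\C{\mathcal C}
\def\F{\mathcal F}
\def\G{\mathcal G}
\def\HH{\mathcal H}
\def\SS{\mathcal S}
\def\T{\mathcal T}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\avg}{avg}

\title[Approximation with inverses and with Jacobians]{Diffeomorphic Approximation of Planar Sobolev Homeomorphisms: Inverses and Jacobians}
\author{Claude}
\date{Autonomous unpublished manuscript}
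\subjclass[2020]{46E35, 74B20}
\keywords{Bi-Sobolev homeomorphism, approximation, prescribed Jacobian}

\begin{document}

\begin{abstract}
Let $f\in W^{1,p}$ be a planar homeomorphism with $f^{-1}\in W^{1,q}$, where $1\leq p,q<\infty$. Then there are diffeomorphisms $f_k$ with $f_k\to f$ in $W^{1,p}$ and $f_k^{-1}\to f^{-1}$ in $W^{1,q}$. This answers a question of Iwaniec, Kovalev and Onninen. For $p>1$ we also approximate planar $W^{1,p}$ homeomorphisms with convergence of neo-Hookean energies, and area-preserving ones by area-preserving diffeomorphisms.
\end{abstract}

\maketitle

\section{Introduction}

The question whether a Sobolev homeomorphism is a strong limit of diffeomorphisms, or of piecewise affine homeomorphisms, is known as the Ball--Evans problem~\cite{Ball,Ball2}. It comes from nonlinear elasticity, where one minimizes
\begin{equation}\label{energy}
I(f)=\int_\Omega W(Df)\,dx
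\end{equation}
among one-to-one deformations, and wants to know whether regular deformations give the same infimum. In realistic models $W(A)\to\infty$ as $\det A\to0$, or else the constraint $\det A=1$ is imposed. Convergence in $W^{1,p}$ then does not imply convergence of $I$. One has also to control how much the approximating maps compress, through their inverses or through their Jacobians.

Let us recall what is known. Approximation in the $W^{1,p}$ norm alone is well understood. In the plane it was obtained by Iwaniec, Kovalev and Onninen~\cite{IKO} for $p>1$ and by Hencl and Pratelli~\cite{HP} for $p=1$, and then extended to Orlicz and rearrangement invariant spaces in~\cite{C,CGSS}. The three-dimensional case is the subject of the recent preprints~\cite{OAI}, while in dimension $n\geq4$ there are counterexamples for small $p$~\cite{CHT}. None of these results controls the derivative of the inverse, or an energy which is singular in the determinant.

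The simultaneous approximation of $f$ and $f^{-1}$ was posed as an open question in~\cite{IKO}; see also~\cite[Question~2]{P}. Daneri and Pratelli~\cite{DP} solved it for bi-Lipschitz maps. Pratelli~\cite{P} solved it when both exponents equal $1$, by combining~\cite{HP} with the identity $\int|Df|=\int|Df^{-1}|$. To our knowledge the question has remained open for larger exponents, including the case $p=q=2$; a related extension problem is studied in~\cite{KO}. Our first result settles it for all exponents.

\begin{thm}\label{main}
Let $1\leq p,q<\infty$, and let $f:\Omega\to\Delta$ be a homeomorphism between open subsets of $\R^2$, with $f\in W^{1,p}(\Omega,\R^2)$ and $f^{-1}\in W^{1,q}(\Delta,\R^2)$. For every $\eps>0$ there is a smooth diffeomorphism $f_\eps$ of $\Omega$ onto $\Delta$ such that
\[
\|f_\eps-f\|_{W^{1,p}}+\|f_\eps^{-1}-f^{-1}\|_{W^{1,q}}+\|f_\eps-f\|_{L^\infty}+\|f_\eps^{-1}-f^{-1}\|_{L^\infty}<\eps\,,
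\]
and $f_\eps-f$ tends to $0$ at $\partial\Omega$. One can also take for $f_\eps$ a locally finitely piecewise affine homeomorphism.
\end{thm}

Our second result concerns the Jacobian $J_f=\det Df$. Recall that $f$ satisfies Lusin's condition $(N)$ if it maps null sets to null sets.

\begin{thm}\label{main2}
Let $1<p<\infty$, and let $f\in W^{1,p}(\Omega,\R^2)$ be a homeomorphism onto $\Delta$ with $J_f>0$ a.e. Let $\varphi:(0,\infty)\to[0,\infty)$ be convex, with $\varphi(J_f)\in L^1(\Omega)$. If $p<2$, assume that $f$ satisfies $(N)$ or that $\varphi$ is nonincreasing. For every $\eps>0$ there is a smooth diffeomorphism $f_\eps$ of $\Omega$ onto $\Delta$ such that
\[
\|f_\eps-f\|_{W^{1,p}}+\|f_\eps-f\|_{L^\infty}+\|\varphi(J_{f_\eps})-\varphi(J_f)\|_{L^1}<\eps\,,
\]
and $f_\eps-f$ tends to $0$ at $\partial\Omega$. If $f$ preserves area, so does $f_\eps$. One can also take for $f_\eps$ a locally finitely piecewise affine homeomorphism.
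\end{thm}

The extra assumption for $p<2$ cannot be dropped: if $\varphi$ is superlinear, the conclusion makes the Jacobians $J_{f_\eps}$ equi-integrable, and this forces $(N)$. The two theorems answer the variational question for the following energies.

\begin{cor}\label{cor}
Let $\Omega$ and $\Delta$ be bounded. Let $W$ be continuous on $\{\det A>0\}$, with $W_0/C-C\leq W\leq C(W_0+1)$ for some $C>0$, where
\[
W_0(A)=|A|^p+\frac{|A|^q}{(\det A)^{q-1}}\qquad\text{or}\qquad W_0(A)=|A|^p+\varphi(\det A)\,.
\]
In the first case let $p,q\geq1$. In the second let $\varphi\geq 0$ be convex, and either $p\geq2$, or $p>1$ and $\varphi$ nonincreasing. Then every Sobolev homeomorphism $f:\Omega\to\Delta$ with $J_f>0$ a.e.\ and $I(f)<\infty$ is the $W^{1,p}$ limit of diffeomorphisms $f_k:\Omega\to\Delta$ with the same boundary values, such that $W(Df_k)\to W(Df)$ in $L^1$.
\end{cor}

Let us be explicit about what is not proved. Theorem~\ref{main2} does not cover $p=1$. The two theorems produce different maps, and we do not claim that one sequence satisfies both conclusions. Finally, as in~\cite{IKO,HP}, smoothness is meant in the open set $\Omega$.

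As for the techniques, we follow~\cite{DP,HP} in treating separately the squares on which $f$ is almost affine, and we borrow from those papers the way of straightening a grid near its vertices. Starting from a grid in the target goes back to~\cite{IKO}. The extension in Section~\ref{sect2} is Kovalev's~\cite{K}, with one of its estimates localized. The main new ingredients are the way of drawing the target grid inside a triangulation adapted to $f$, and the extension with prescribed Jacobian of Section~\ref{sect3}.

\subsection{Brief description of the proof}

Fix a small length $\sigma$ in the target, and let $\ell(x)$ be the radius at which the oscillation of $f$ around $x$ reaches a small multiple of $\sigma$. The ratio $\sigma/\ell$ is bounded by the maximal function of $Df$. Hence, if we triangulate $\Omega$ at scale $\ell$, we may stretch \emph{every} triangle to length $\sigma$ and lose only a constant factor in energy. This allows us to forget what $f$ does below the scale $\sigma$.

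We take a grid of size $\sigma$ in $\Delta$ and replace its preimage by a nearby graph made of edges of the triangulation. Then we fill in the faces. For Theorem~\ref{main} we use a conformal map, and the inverse is controlled by the perimeter of the face. For Theorem~\ref{main2} we rearrange the faces into thickened trees, and map each tree onto a family of nested thin bands whose areas we can prescribe.

The resulting maps have the right energy only up to a constant. However, they are uniformly bi-Lipschitz on the squares where $f$ is almost affine and nondegenerate. On these squares we straighten them, keeping control of the Jacobian, and this gives strong convergence.

\subsection{Preliminaries and notation}

Arguing on each component, and reflecting if necessary, we assume that $\Omega$ is connected and that all homeomorphisms preserve orientation. We write $\B(x,r)$ for a disk, $\DD$ for the unit disk, and $\avg_E u$ for the mean of $u$ on $E$. Matrices carry the operator norm, so $|A^{-1}|\det A=|A|$ when $\det A>0$. The letter $K$ denotes universal constants, and $a\approx b$ means $a/K\leq b\leq Ka$. The constants $C$ (large) and $c$ (small) may depend on a parameter $L\geq 1$. A map is \emph{PL} if it is continuous and affine on each triangle of a locally finite triangulation. Two triangles are \emph{adjacent}, or one \emph{step} apart, if they share a side. We will use the following facts.

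\smallskip\noindent{\bf (P1)} (See~\cite{HK}, and also~\cite{P}.) A planar homeomorphism $f\in W^{1,1}_{\rm loc}$ is differentiable a.e. The change of variables formula holds on the set $\Omega_+$ of the points of differentiability with $J_f>0$. One has $\int_EJ_f\leq|f(E)|$, with equality under $(N)$, and $(N)$ holds if $f\in W^{1,2}_{\rm loc}$. If $f^{-1}\in W^{1,1}_{\rm loc}$, then $Df=0$ a.e.\ outside $\Omega_+$ and $Df^{-1}=0$ a.e.\ outside $f(\Omega_+)$. If $J_f>0$ a.e., then $f^{-1}\in W^{1,1}_{\rm loc}$.

\smallskip\noindent{\bf (P2)} (See~\cite{Moise}.) A PL homeomorphism between the boundaries of two Jordan polygons extends to a PL homeomorphism between the polygons.

\smallskip\noindent{\bf (P3)} Let $h:U\to V$ be a homeomorphism of open sets, and let $g$ be PL or smooth on $U$, with positive Jacobian. If $g-h$ is bounded and $|g-h|\leq\frac12\dist(h,\partial V)$, then $g$ is a homeomorphism onto $V$. Indeed, $g$ is open, and it has degree one because the linear homotopy to $h$ is proper. In the same way, if $g$ is defined on a compact polygonal set $D\subseteq U$ and $g=h$ on $\partial D$, then $g$ is a homeomorphism onto $h(D)$.

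\smallskip\noindent{\bf (P4)} Let $s$ be a positive $1$-Lipschitz function on an open set $U$, with $s\leq\dist(\cdot,\partial U)$. Consider the maximal dyadic squares whose side $a$ satisfies $10a\leq s$ on the square. On each of them $s\leq23a$, so the sides of touching squares have ratio at most $2$. Join the center of each square to all the corners which lie on its boundary. We call the result the \emph{standard triangulation} associated with $s$. Its triangles are right and isosceles, and $s/33\leq\diam T\leq s/10$ on $T$. Within a fixed number of steps from a triangle only finitely many configurations occur, up to similarity.

\section{Extension from the boundary of a polygon\label{sect2}}

In this section we prove the extension result needed for Theorem~\ref{main}. As in~\cite{K}, we compose a conformal map with a Beurling--Ahlfors extension~\cite{BA}.

\begin{thm}\label{extension}
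Let $R$ be a closed Jordan polygon made of triangles of the standard triangulation associated with a function $\ell$. Let $\gamma:\partial\DD\to\partial R$ be a bi-Lipschitz homeomorphism. Assume that $\gamma$ is $N$-Lipschitz, and that the tangential derivative of $\gamma^{-1}$ is at most $L/\ell$ a.e.\ on $\partial R$. Then $\gamma^{-1}$ extends to a bi-Lipschitz homeomorphism $G:R\to\overline\DD$ with
\[
|DG|\leq KL/\ell\,,\qquad |DG^{-1}|\leq KN\qquad\text{a.e.}
\]
\end{thm}

\begin{proof}
We divide the proof into three steps.

\step{1}{The conformal map.}
Let $d(w)=\dist(w,\partial R)$, and let $\Phi:\overline\DD\to R$ be a homeomorphism, conformal in $\DD$, such that $\Phi(0)$ maximizes $d$ on $R$. Since $R$ is a union of triangles and $\diam R\leq2N$,
\begin{equation}\label{center}
\ell(w)/K\leq d(\Phi(0))\leq2N\qquad\forall\,w\in R\,.
\end{equation}
Koebe's theorem gives $(1-|z|)|\Phi'(z)|\approx d(\Phi(z))$. Beurling's projection theorem gives the following bounds for the harmonic measure $\omega$ of $R$, for $\xi\in\partial R$ and $M,\rho>0$ (see~\cite[Chapters~I and~III]{GM}):
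\begin{equation}\label{beurling}
\omega\big(w,\partial R\setminus\B(w,Md(w))\big)\leq\frac K{\sqrt M}\,,\qquad
\omega\big(w,\partial R\cap\B(\xi,\rho)\big)\leq K\sqrt{\frac\rho{d(w)}}\,.
\end{equation}
On the annulus $e^{-2\pi}\leq|z|<1$ write $z=e^{2\pi i(x+iy)}$ with $0<y\leq1$, and set $w=\Phi(z)$. Then $|\Phi'(z)|\approx d(w)/y$. For a real interval $I$ let $\widehat I=\Phi(e^{2\pi iI})$. The Poisson formula gives a universal $c_0>0$ such that
\begin{equation}\label{poisson}
\omega(w,\widehat I)\geq c_0\qquad\text{if } I\subseteq[x-2y,x+2y]\text{ and }|I|=y/2\,.
\end{equation}

\step{2}{Definition of $G$.}
Write $\gamma^{-1}(\Phi(e^{2\pi ix}))=e^{2\pi i\psi(x)}$, with $\psi$ continuous, increasing, and $\psi(x+1)=\psi(x)+1$. Set
\[
u_+=\avg_{[x,x+y]}\psi\,,\qquad u_-=\avg_{[x-y,x]}\psi\,,\qquad
B(x+iy)=\frac{u_++u_-}2+i(u_+-u_-)\,.
\]
The numbers $\alpha_\pm=|\psi(x\pm y)-\psi(x)|$ and $\beta_\pm=|\psi(x\pm y)-u_\pm|$ satisfy $0<\beta_\pm\leq\alpha_\pm\leq1$, and
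\[
\frac{\partial(u_-,u_+)}{\partial(x,y)}=\frac1y\begin{pmatrix}\alpha_-&-\beta_-\\ \alpha_+&\beta_+\end{pmatrix}.
\]
The determinant is at least $(\alpha_-+\alpha_+)\min\beta_\pm/y^2$. Hence $B$ is a local $C^1$ diffeomorphism, with $|DB|\leq K(\alpha_-+\alpha_+)/y$ and $|(DB)^{-1}|\leq Ky/\min\beta_\pm$. It extends continuously by $\psi$ to $y=0$, it is a horizontal translation on $y=1$, and its imaginary part increases with $y$. So it induces a covering of degree one, that is a homeomorphism, of $(\R/\Z)\times[0,1]$.

We transfer $B$ to the annulus, extend it by a rotation to the inner disk, and let $G$ be the composition of this map with $\Phi^{-1}$. On the inner disk $|\Phi'|\approx d(\Phi(0))$, so there the claim follows from~\eqref{center}. Elsewhere
\begin{equation}\label{twobounds}
|DG(w)|\leq K\,\frac{\alpha_-+\alpha_+}{d(w)}\,,\qquad|(DG(w))^{-1}|\leq K\,\frac{d(w)}{\min\beta_\pm}\,.
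\end{equation}

\step{3}{The two estimates.}
Let $I=[x+y/2,x+y]$. By~\eqref{poisson} and the second bound in~\eqref{beurling}, $\diam\widehat I\geq d(w)/K$. Since $\gamma$ is $N$-Lipschitz, $\beta_+\geq\frac12|\psi(I)|\geq d(w)/(KN)$. The same holds for $\beta_-$, and so $|DG^{-1}|\leq KN$.

It remains to show that $\alpha_-+\alpha_+\leq KLd(w)/\ell(w)$. Fix a universal $M$ for which the first bound in~\eqref{beurling} is less than $c_0$. Since $\alpha_\pm\leq1$, we may assume that $d(w)/\ell(w)$ is below a small universal constant. Then the edges of the triangulation which meet $\B(w,Md(w))$ have a common vertex, and at most two of them lie on $\partial R$. Hence $\partial R\cap\B(w,Md(w))$ is contained in an arc $J\subseteq\partial R$ of length at most $Kd(w)$.

By~\eqref{center} and~\eqref{beurling}, $\omega(\Phi(0),J)\leq1/2$, so $\partial R\setminus J$ corresponds to intervals of length at least $1/2$. If one of them met $[x-y,x+y]$, then~\eqref{poisson} would give $\omega(w,\partial R\setminus J)\geq c_0$, against the choice of $M$. Therefore $[x-y,x+y]$ is mapped into $J$, and $\alpha_-+\alpha_+\leq\HH^1(\gamma^{-1}(J))\leq KLd(w)/\ell(w)$.
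\end{proof}

\section{Extension with prescribed Jacobian\label{sect3}}

This section contains the extension result needed for Theorem~\ref{main2}. We begin with two lemmas. The first is a quantitative PL version of Moser's theorem~\cite{Moser}; for a qualitative one see~\cite{HePa}.

A \emph{weight} $m$ on a triangulation assigns a positive number to each triangle. We call $\mu_m$ the measure with mass $m(T)$ and constant density on each $T$. A \emph{flux} is an antisymmetric function $F$ of pairs of adjacent triangles, and $\operatorname{div}F(T)=\sum_{T'}F(T,T')$.

\begin{lemma}\label{moser}
Consider a triangulation of an open set, or of a compact polygonal set, with all angles at least $1/L$. Let $m$ and $m'=m+\operatorname{div}F$ be weights. Assume that $m(T')$, $m'(T')$ and $|F(T,T')|$ are at most $L\min\{m(T),m'(T)\}$ whenever $T'$ is equal or adjacent to $T$. Then there is a PL homeomorphism $\Psi$ of the set onto itself, equal to the identity on the boundary edges, which moves points by at most $C$ steps and satisfies
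\[
\Psi_\#\mu_m=\mu_{m'}\,,\qquad|D\Psi|+|D\Psi^{-1}|\leq C\,.
\]
If $|F(S,\cdot)|\leq\delta m(S)$ for all $S$ within $C$ steps of $T$, then $\avg_T|D\Psi-{\rm Id}|\leq C\delta$.
\end{lemma}

\begin{proof}
Identify two adjacent triangles, affinely on each, with the upper and lower halves of $\{|x|+|y|\leq1\}$. For $|t|<1$ let $E_t$ be affine in each quadrant, fix the four corners, and send the origin to $(0,t)$. Its Jacobian is $1-t$ on the upper half and $1+t$ on the lower half. So $E_{t'}^{-1}\circ E_t$ fixes the boundary, and turns masses in the ratio $(1-t):(1+t)$ into masses in the ratio $(1-t'):(1+t')$, keeping the density constant on each half. We call this map a \emph{move}. If both ratios lie in $[1/C,C]$, the move is uniformly bi-Lipschitz. Its derivative is then within $C|t-t'|$ of the identity outside a set of relative measure $C|t-t'|$.

Color the edges with five colors, so that the sides of each triangle have different colors. The moves across the edges of one color can be done simultaneously. Fix an integer $n\in[6L,7L]$ and run $n$ times through the five colors, each time transferring the mass $F/n$. All intermediate weights differ from a convex combination of $m$ and $m'$ by at most $\frac12\min\{m,m'\}$, so the ratios stay bounded. The composition of these $5n$ maps is $\Psi$. The last claim holds for each move, and passes to the composition by the chain rule and a change of variables.
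\end{proof}

\begin{remark}\label{equalize}
On a triangulated Jordan polygon, two weights with the same total mass differ by the divergence of a flux bounded by that mass: use a spanning tree of the adjacency graph. So the lemma applies, with a constant depending only on the triangulation and on the largest ratio between values of the weights.
\end{remark}

\begin{lemma}\label{trapezoid}
Let $P$ be a trapezoid whose parallel sides have lengths $\lambda_0,\lambda_1$, with ratio in $[1/L,L]$. There is a PL homeomorphism of $[0,1]^2$ onto $P$ which maps sides affinely onto sides, has constant Jacobian, and has derivative at most $C\diam P$.
\end{lemma}

\begin{proof}
Join the corners of $P$ to the midpoint of its midline. With $t=\lambda_0/(\lambda_0+\lambda_1)$, the four triangles occupy, in cyclic order, the fractions $t/2,\,1/4,\,(1-t)/2,\,1/4$ of the area. The same fractions arise by joining the corners of the square to $(t,1/2)$. Map the triangles affinely onto each other.
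\end{proof}

\begin{definition}
Let $Y$ be a plane tree with $n\geq1$ edges and all degrees at most $3$. A walk around $Y$, starting at a leaf called the \emph{root}, has $2n$ steps. We write $i'$ for the other step along the same edge as step $i$. Put unit squares $Q_1,\dots,Q_{2n}$ side by side in a cycle, and glue the bottom of each $Q_i$ to the bottom of $Q_{i'}$, reversing the direction. The result is the \emph{ribbon} $X_Y$. It is a closed disk, bounded by the top sides of the squares.

The \emph{model disk} $X$ is $[0,1]^2$ with the identifications $(0,y)\sim(1,y)$ and $(x,0)\sim(1-x,0)$. Its boundary is the top side, a circle of length $1$.
\end{definition}

The point of the next result is that the constant does not depend on $Y$.

\begin{thm}\label{extension2}
Let $m_1,\dots,m_{2n}>0$ have sum $1$. Let $b:\partial X_Y\to\partial X$ be a homeomorphism which maps the top of $Q_i$, at constant speed, onto an arc of length $b_i$. Assume that $b_i/m_i$ and $m_{i'}/m_i$ lie in $[1/L,L]$ for all $i$. Then $b$ extends to a PL homeomorphism $G:X_Y\to X$ with $|DG|\leq C(L)$ and $J_G=m_i$ on $Q_i$.
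\end{thm}

\begin{proof}
We first obtain Jacobians of the right order, and then correct them.

\step{1}{The bands.}
Let $\tau_i=\tau_{i'}=(m_i+m_{i'})/2$, and divide $[0,1]$ into consecutive intervals $I_i$ of lengths $\tau_i$. Let $\chi:[0,1]\to[0,1/2]$ be the contour function of $Y$. That is, $\chi(0)=0$, and the slope of $\chi$ on $I_i$ is $1$ if step $i$ moves away from the root and $-1$ otherwise.

Consider an edge, with steps $i<i'$, and write $I_i=[x_0,x_0+\tau]$ and $I_{i'}=[x_1-\tau,x_1]$. For $0\leq t\leq\tau$ we have $\chi(x_0+t)=\chi(x_1-t)$. Let $U_t$ be the path which descends vertically from $(x_0+t,1)$ to the graph of $\chi$, runs horizontally to the abscissa $x_1-t$, and climbs to $(x_1-t,1)$. These paths fill the \emph{band} of the edge. The bands tile $[0,1]^2$: their vertical parts tile the region above the graph of $\chi$, and their horizontal parts tile the region below it.

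Parametrize a band by $t$ and by the arc length $s$ along $U_t$. The length of $U_t$ is affine in $t$, with slope $-4$, so $(t,s)$ ranges over a trapezoid. The parametrization is affine on each of the three parts of the band, it preserves area, and its derivative is at most $K$.

\step{2}{A first homeomorphism.}
Each visit of the walk to a vertex $v$ corresponds to an endpoint $x$ of the intervals $I_i$, and $\chi(x)$ depends only on $v$. We define a point $P_v$ as follows. For the root, $P_v=(1/2,0)$. Otherwise $P_v=(x,\chi(x))$, where $x$ is the second visit if $v$ has degree $3$, and the first visit if $v$ has degree $1$ or $2$. The \emph{prong} of a visit $x$ to $v$ is the path which descends from $(x,1)$ to the graph of $\chi$ and then runs horizontally to $P_v$. Its length is between $1/2$ and $2$. The prongs of $x=0$ and $x=1$ are identified in $X$.

Let $vw$ be an edge, with $v$ closer to the root. By the choice of $P_v$ and $P_w$, the path $U_0$ consists of the prongs of $x_0$ and $x_1$, and $U_\tau$ consists of those of $x_0+\tau$ and $x_1-\tau$. (The last two coincide if $w$ is a leaf.) In the coordinates $(t,s)$, cut the band along the segment from $P_v$ to $P_w$. We get two trapezoids of height $\tau$, whose parallel sides are prongs. By Lemma~\ref{trapezoid} we map $Q_i$ and $Q_{i'}$ onto them, sending the vertical sides to the prongs and the bottoms to the cut.

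All prongs and cuts are parametrized at constant speed. So these maps fit together into a PL homeomorphism $G_0:X_Y\to X$ with $|DG_0|\leq K$. It maps the top of $Q_i$ affinely onto $I_i\times\{1\}$, and its Jacobian on $Q_i$ is a constant $a_i\in[\tau_i/2,2\tau_i]$.

\step{3}{Correction of the areas and of the boundary values.}
For a small $\kappa=\kappa(L)>0$ set
\[
w_i=\frac{m_i-\kappa(a_i+\tau_i/2+b_i/2)}{1-2\kappa}\,.
\]
Then $m_i/2\leq w_i\leq2m_i$ and $\sum w_i=1$. Divide the horizontal sections of $[0,1]^2$ at the heights $\kappa,\,2\kappa,\,1-\kappa,\,1$ into consecutive intervals of lengths $\tau_i,\,w_i,\,w_i,\,b_i$ respectively. Joining corresponding intervals, we obtain for each $i$ a column of three trapezoids.

Cut $Q_i$ into four equal horizontal slabs, each identified affinely with a unit square. Map the lowest slab by $G_0$ followed by $(x,y)\mapsto(x,\kappa y)$, and map the other three onto the trapezoids by Lemma~\ref{trapezoid}. This defines a PL homeomorphism $X_Y\to X$ with derivative at most $C$. Its Jacobian on each slab is a constant in $[m_i/C,Cm_i]$, and the image of $Q_i$ has area
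\[
\kappa a_i+\kappa\,\frac{\tau_i+w_i}2+(1-3\kappa)w_i+\kappa\,\frac{w_i+b_i}2=m_i\,.
\]
By Remark~\ref{equalize}, we make the Jacobian equal to $m_i$ by precomposing with a $C$-bi-Lipschitz PL map of $Q_i$ which fixes $\partial Q_i$. The boundary values now differ from $b$ by a rotation. We remove it by composing with a shear $(x,y)\mapsto(x+\theta y\bmod1,y)$, with $0\leq\theta<1$.
\end{proof}

\section{Proof of Theorems~\ref{main} and~\ref{main2}\label{sect4}}

We first build the rough approximations, then show how to straighten and smooth them, and finally put the pieces together.

\subsection{How to draw a grid in the domain}

Let $f:\Omega\to\Delta$ be a $W^{1,1}_{\rm loc}$ homeomorphism. A \emph{scale} is a $\frac1{100}$-Lipschitz function $\sigma:\Delta\to(0,1]$ with $\sigma\leq\frac1{100}\dist(\cdot,\partial\Delta)$. It is almost constant on each disk $\B(y,\sigma(y))$, so in local estimates we omit its argument. We fix a scale and two universal constants $0<\eta\ll\kappa\ll1$, and we set
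\[
\ell(x)=\sup\Big\{\rho:\ \B(x,\rho)\subseteq\Omega,\ \diam f(\B(x,\rho))\leq\eta\inf_{\B(x,\rho)}\sigma\circ f\Big\}\,.
\]
The condition passes to smaller disks, so $\ell$ is positive and $1$-Lipschitz. The disk $\B(x,\ell(x))$ is compactly contained in $\Omega$, because its image is compactly contained in $\Delta$. By maximality, this image has diameter at least $\eta\sigma(f(x))/2$.

\begin{lemma}\label{osc}
For every $x\in\Omega$,
\[
\frac{\sigma(f(x))}{\ell(x)}\leq\frac K{\ell(x)^2}\int_{\B(x,2\ell(x))\cap\Omega}|Df|\,.
\]
\end{lemma}

\begin{proof}
Write $\ell=\ell(x)$ and $\sigma=\sigma(f(x))$. For $0<t\leq1$ let $V_t\subseteq\Omega$ be the preimage of $\overline{\B(f(x),t\sigma)}$, which is a closed Jordan domain. Consider the circles $\partial\B(x,\rho)$ with $\ell<\rho<2\ell$.

Suppose that one of them misses $V_{1/2}$. Then every radial segment from $\partial\B(x,\ell)\subseteq V_\eta$ to that circle has an initial part, contained in $V_{1/2}$, whose image has length at least $\sigma/4$.

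Suppose instead that all of them meet $V_{1/2}$. A circle which leaves $V_1$ contains an arc whose image has length at least $\sigma/2$. A circle contained in $V_1$ bounds a disk contained in $V_1$, so its image has diameter at least $\diam f(\B(x,\ell))\geq\eta\sigma/2$. In both cases we conclude by integrating in polar coordinates.
\end{proof}

Let $\T$ and $\SS$ be the standard triangulations of $\Omega$ and $\Delta$ associated with $\ell$ and $\sigma$. Thus $\diam f(T)\leq\eta\sigma$ for $T\in\T$. Let $\G$ be the grid in $\Delta$ obtained by joining the barycenter of each triangle of $\SS$ to the midpoints of its sides. Its vertices are the barycenters, of degree $3$, and the midpoints, of degree $2$. Its closed faces $H$ are polygons of size $\approx\sigma$, one around each vertex of $\SS$, and they have finitely many shapes.

For a continuum $E\subseteq\Delta$, let $\Sigma(E)$ be the union of the sides of the triangles of $\T$ which meet $f^{-1}(E)$. It is a finite connected graph, and its image lies within $2\eta\sigma$ of $E$.

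\begin{lemma}\label{grid}
There is an embedding $\gamma$ of $\G$ into the union of the edges of $\T$, sending vertices to vertices and with constant speed on each edge, such that:
\begin{enumerate}[(i)]
\item if $e$ is a vertex or an edge of $\G$, then $f(\gamma(e))$ lies within $3\kappa\sigma$ of $e$;
\item the curves $\gamma(\partial H)$ are the positively oriented boundaries of closed Jordan polygons $R_H$ which tile $\Omega$;
\item if $f^{-1}\in W^{1,1}_{\rm loc}$, then $\HH^1(\partial R_H)\leq K\sigma(y)\avg_{\B(y,\sigma(y))}|Df^{-1}|$ for all $y\in H$.
\end{enumerate}
\end{lemma}

\begin{proof}
For each vertex $v$ of $\G$ choose a circle $O_v$ centered at $v$, with radius between $\kappa\sigma$ and $2\kappa\sigma$. For each edge $e$ choose a translate $e^*$ by a normal vector of length at most $\eta\sigma$. If $f^{-1}\in W^{1,1}_{\rm loc}$, Fubini's theorem allows us to do this so that, for each of these curves $E$, the length of $f^{-1}(E)$ is at most $K/\sigma$ times the integral of $|Df^{-1}|$ over the $3\kappa\sigma$-neighborhood of $v$, or of $e$.

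The same bound then holds for the length of $\Sigma(E)$. Indeed, let $T$ meet $f^{-1}(E)$ at a point $x$. Since $\diam E>\eta\sigma$, the curve $f^{-1}(E)$ leaves $\B(x,\ell(x))$. So it has length at least $\ell(x)/2\geq\diam T$ inside $\B(x,\ell(x)/2)$. These disks, one for each $T$, have bounded overlap.

For $e=vw$, the graph $\Sigma(e^*)$ meets the disjoint graphs $\Sigma(O_v)$ and $\Sigma(O_w)$. Let $P_e$ be a shortest path in $\Sigma(e^*)$ from one to the other. It meets them only at its endpoints, so none of its edges meets $f^{-1}(O_v\cup O_w)$. Hence $f(P_e)$ lies outside both circles, and within $K\eta\sigma$ of $e$. Since $\eta\ll\kappa\ll1$, the paths $P_e$ are pairwise disjoint, and $P_e$ misses $\Sigma(O_u)$ for $u\neq v,w$.

In $\Sigma(O_v)$ take a minimal tree containing the two or three endpoints of the paths arriving there. Together with these paths it forms an arc or a tripod. Let $\gamma(v)$ be any vertex of the tree in the first case, and the branch point in the second. The union of all the trees and paths is then an embedded copy of $\G$, and it satisfies (i) and (iii).

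By (i), $f(\gamma(\partial H))$ is homotopic to $\partial H$ inside the $3\kappa\sigma$-neighborhood of $\partial H$. So it winds once around the points of $H$ outside this neighborhood, and it bounds a Jordan domain compactly contained in $\Delta$. Hence $\gamma(\partial H)$ is the positively oriented boundary of a polygon $R_H\subseteq\Omega$, and these polygons form a locally finite family. Each edge of $\gamma(\G)$ is run once in each direction, so the sum of the characteristic functions of the $R_H$ is a.e.\ constant on $\Omega$. It equals $1$ near the preimage of a vertex of $\SS$, which proves (ii).
\end{proof}

\subsection{The rough approximations}

Both approximations will satisfy
\begin{equation}\label{rough}
|g-f|\leq K\,\sigma\circ f\,,\qquad|Dg|\leq K\,\frac{\sigma\circ f}\ell\,.
\end{equation}

\begin{prop}\label{rough1}
If $f^{-1}\in W^{1,1}_{\rm loc}$, there is a locally bi-Lipschitz homeomorphism $g:\Omega\to\Delta$, piecewise linear on each $\partial R_H$, which satisfies~\eqref{rough} and
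\[
|Dg^{-1}(y)|\leq K\avg_{\B(y,\sigma(y))}|Df^{-1}|\qquad\text{for a.e. }y\in\Delta\,.
\]
\end{prop}

\begin{proof}
Each path $\gamma(e)$ is made of whole edges of $\T$, so its length is at least $\ell(x)/K$ for each of its points $x$. Hence $\gamma^{-1}$ has speed at most $K\sigma/\ell$, while on $\partial H$ the speed of $\gamma$ is at most $K\HH^1(\partial R_H)/\sigma$. Each $H$ is a $K$-bi-Lipschitz image of a disk of radius $\sigma$. It is now enough to extend $\gamma^{-1}$ to each $R_H$ by Theorem~\ref{extension}, and to use Lemma~\ref{grid}.
\end{proof}

For the second approximation we must first choose the Jacobian. Fix a partition of $\Omega$ into Borel sets $T^\circ$ with $\operatorname{int}T\subseteq T^\circ\subseteq T$, and let $j_0(T)=|f(T^\circ)|/|T|$. For functions $u$ on $\T$ define
\[
Pu(T)=u(T)+\sum_{T'\text{ adjacent to }T}\frac{\min\{|T|,|T'|\}}{3|T|}\,\big(u(T')-u(T)\big)\,.
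\]
Then $Pu(T)$ is a convex combination of values of $u$, in which each neighbor has coefficient at least $1/6$. Moreover $P$ is symmetric with respect to area, so it preserves $\sum|T|u(T)$. We set
\begin{equation}\label{defj}
j=\sum_{n\geq0}2^{-n-1}P^nj_0\,.
\end{equation}
Notice that $j\equiv1$ if $f$ preserves area.

\begin{prop}\label{rough2}
The series~\eqref{defj} converges, and there is a PL homeomorphism $g:\Omega\to\Delta$ which satisfies~\eqref{rough} and has $J_g=j(T)$ on every $T\in\T$.
\end{prop}

\begin{proof}
Let $m_0(T)=|T|j_0(T)$, $m(T)=|T|j(T)$ and $\mu=\mu_m$. We look for a map which carries $\mu$ to the Lebesgue measure.

\step{I}{The weights.}
Let $y\in H$. By induction, the triangles within $n$ steps of $R_H$ have images in the disk centered at $y$ of radius $(1+2\eta)^n\sigma(y)$. Hence
\begin{equation}\label{uppermass}
\mu(R_H)\leq\sum_{n\geq0}2^{-n-1}\pi(1+2\eta)^{2n}\sigma(y)^2\leq K\sigma^2\,.
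\end{equation}
In particular $j$ is finite. From $2j=j_0+Pj$ we get, for adjacent $T$ and $T'$,
\begin{equation}\label{weights}
m\geq m_0/2\,,\qquad m(T)\approx m(T')\,,\qquad m=m_0+\operatorname{div}F_0\,,
\end{equation}
where $F_0(T,T')=\frac13\min\{|T|,|T'|\}(j(T')-j(T))$, so that $|F_0(T,T')|\leq Km(T)$.

\step{II}{A spanning forest.}
For each vertex $u$ of degree $2$ of $\G$, choose an edge of $\T$ in $\gamma(\G)$ with endpoint $\gamma(u)$, and call it a \emph{crossing edge}. Removing the interiors of the crossing edges splits $\gamma(\G)$ into disjoint trees $\F_v$, one for each vertex $v$ of degree $3$. We enlarge these trees by repeatedly adding an edge which joins one of them to a vertex not yet used. We do it in the following order.

For an edge $e$ of $\G$ with endpoint $v$ of degree $3$, let $B_e$ be the closed disk of radius $\sqrt\kappa\,\sigma$ centered at the midpoint of $e$. The graphs $\Sigma(B_e)$ are connected and pairwise disjoint. By Lemma~\ref{grid}~(i), $\Sigma(B_e)$ meets $\F_v$ and no other tree. We first attach all the vertices of $\Sigma(B_e)$ to $\F_v$, for every $e$. Then we attach in any way the remaining vertices, which are finitely many in each $R_H$.

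Each $\F_v$ is now a finite tree, contained in the three polygons $R_H$ with $v\in H$. We call \emph{free} the edges of $\T$ which are neither forest edges nor crossing edges. Cutting $R_H$ along the forest gives a triangulated disk without interior vertices. So the triangles of $R_H$, linked across the free edges, form a tree.

\step{III}{The cells.}
We now thicken the trees $\F_v$ and these dual trees until they touch, as in the classical construction of the contour of a spanning tree. For an edge of $\T$, consider the quadrilateral spanned by its endpoints and by the barycenters of the two triangles containing it. Divide it into four triangles at the midpoint of the edge. Identify it, affinely on each of them, with $\{|a|+|b|\leq1\}$, so that the edge becomes $\{b=0\}$. Paint black the set
\[
\{|b|\leq1/2\}\,,\qquad\{|a|\geq1/2\}\,,\qquad\text{or}\qquad\{|b|\leq|a|\}\,,
\]
for a forest edge, a free edge, or a crossing edge respectively. Paint white the closure of the rest. The colors agree along the sides of the quadrilaterals. The interface between the colors consists of \emph{links}: six segments in each $T\in\T$, each of length $\approx\diam T$.

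The \emph{chord} of a forest edge is $\{a=0,\,|b|\leq1/2\}$, and that of a free edge is $\{b=0,\,|a|\leq1/2\}$. The chords are pairwise disjoint. Cutting along them, and at the midpoints of the crossing edges, we divide the two colors into polygonal \emph{tiles}: a black one around each vertex of $\T$, and a white one inside each triangle. Let $\C_v$ be the union of the tiles of the vertices of $\F_v$, and let $\C_H$ be the union of the tiles of the triangles of $R_H$. We call these sets \emph{cells}. The tiles of a cell meet only along chords, in the pattern of a tree, so every cell is a Jordan polygon.

The cell $\C_H\subseteq R_H$ touches $\partial R_H$ exactly at the midpoints of the crossing edges. These points divide $\partial\C_H$ into arcs $\alpha_{v,H}$, one for each vertex $v\in H$ of degree $3$, in the cyclic order of $\partial H$. The region between $\alpha_{v,H}$ and $\partial R_H$ is black and touches $\F_v$, so it belongs to $\C_v$. Consequently $\partial\C_v$ is the union of the three arcs $\alpha_{v,H}$ with $v\in H$.

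Give each link the weight $m(T)$ of the triangle containing it. We claim that
\begin{equation}\label{arcmass}
\text{each arc $\alpha_{v,H}$ has total weight $\approx\sigma^2$, and each cell has $\mu(\C)\approx\sigma^2$.}
\end{equation}
The upper bounds follow from~\eqref{uppermass}. For the lower bounds take an edge $e\subseteq\partial H$ at $v$. A triangle $T\subseteq R_H$ whose image meets $B_e$ has its vertices in $\F_v$, so its links belong to $\alpha_{v,H}$. By~\eqref{weights}, these triangles have total weight at least $\frac12|B_e\cap f(\operatorname{int}R_H)|$. This is at least $\sigma^2/K$, because $f(\operatorname{int}R_H)$ contains the points of $H$ farther than $3\kappa\sigma$ from $\partial H$. Both $\C_v$ and $\C_H$ contain a fixed fraction of each of these triangles, and~\eqref{arcmass} follows.

\step{IV}{Every cell is a ribbon.}
In each tile draw a polygonal tree with degrees at most $3$ which meets the boundary of the tile exactly at the midpoints of its chords, these being leaves. The tree cuts the tile into disks. Each disk is bounded by a walk along the tree, two half-chords, and an arc made of links. Join the intermediate vertices of the walk to distinct interior points of the arc, by disjoint polygonal paths. Having inserted enough vertices of degree $2$ in the tree, we can arrange that all endpoints of links inside the arc are among these points.

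The tile is now divided into topological quadrilaterals, each with one side on the tree and the opposite side inside a link. By (P2), parametrize each of them by a PL map of the unit square with constant speed on every side. Up to similarity there are finitely many tiles, together with their links, chords and intersections with the triangles of $\T$. We make all the above choices once for each type.

The trees in the tiles of a cell $\C$ join into a tree $Y$ with degrees at most $3$. The parametrizations join into a PL homeomorphism $\Theta:X_Y\to\C$ with $|D\Theta^{-1}|\leq K/\ell$. The squares $Q_i$ and $Q_{i'}$ go into the same tile. If $T$ meets that tile, then $\mu(\Theta(Q_i))\approx m(T)$, and the top of $Q_i$ covers a fraction $\approx1$ of a link. The pullback of $\mu$ to $Q_i$ has density $\approx m(T)$, constant on each triangle of a triangulation taken from a finite list. By Remark~\ref{equalize} we can modify $\Theta$ inside each $Q_i$, keeping all these properties, so that this density is constant on $Q_i$.

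\step{V}{A homeomorphism which is correct on each cell up to a factor.}
Divide each triangle of $\SS$ into four at the midpoints of its sides, and call $\SS^*$ the new triangulation. Let $\C_v^*$ be the middle triangle containing $v$. Let $\C_H^*$ be the union of the triangles of $\SS^*$ at the vertex of $\SS$ which lies in $H$. If $v\in H$, these two polygons share a side $\alpha^*_{v,H}$. By Step~III, the polygons $\C^*$ tile $\Delta$ with the same incidences and orientations as the cells $\C$ tile $\Omega$.

Let $g_1$ map each $\alpha_{v,H}$ onto $\alpha^*_{v,H}$, sending every link affinely onto a segment of length proportional to its weight. By~\eqref{arcmass}, a link in $T$ has an image of length $\approx m(T)/\sigma$.

The polygons $\C^*$ have finitely many shapes. So, by (P2) and Remark~\ref{equalize}, there are PL homeomorphisms $\Xi:X\to\C^*$ with constant Jacobian, constant speed on the boundary, and $|D\Xi|\leq K\sigma$. Apply Theorem~\ref{extension2} with
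\[
m_i=\mu(\Theta(Q_i))/\mu(\C)\,,\qquad b=\Xi^{-1}\circ g_1\circ\Theta\,.
\]
The numbers $m_i$, $m_{i'}$ and $b_i$ are all $\approx m(T)/\sigma^2$, so $L$ is universal. Setting $g_1=\Xi\circ G\circ\Theta^{-1}$ on each cell, we get a PL homeomorphism $g_1:\Omega\to\Delta$ which satisfies~\eqref{rough}. The measure $(g_1)_\#\mu$ has constant density $\mu(\C)/|\C^*|\approx1$ on each $\C^*$. Hence it equals $\mu_{m^*}$ for a weight $m^*$ on $\SS^*$ with $m^*(S)\approx|S|$.

\step{VI}{Removing the factors.}
For $T\in\T$ consider the two probability vectors on $\SS^*$ given by
\[
p_T(S)=\frac{|g_1(T)\cap S|_*}{m(T)}\,,\qquad q_T(S)=\frac{|f(T^\circ)\cap S|}{m_0(T)}\,,
\]
where $|\cdot|_*$ is the measure $(g_1)_\#\mu$. Then $m^*(S)=\sum_Tm(T)p_T(S)$ and $|S|=\sum_Tm_0(T)q_T(S)$. By~\eqref{weights},
\[
m^*(S)-|S|=\sum_Tm(T)\,(p_T-q_T)(S)+\sum_{\{T,T'\}}F_0(T,T')\,(q_T-q_{T'})(S)\,.
\]
Each vector $p_T-q_T$ or $q_T-q_{T'}$ has sum zero and is supported within $K$ steps of $f(T)$. So it is the divergence of a flux, bounded by $1$, supported within $K$ steps of $f(T)$. By~\eqref{uppermass}, the coefficients of the terms which involve a given $S$ have absolute values adding up to at most $K|S|$.

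Therefore Lemma~\ref{moser} applies with a universal $L$, and gives a PL homeomorphism $\Psi$ of $\Delta$ which carries $\mu_{m^*}$ to the Lebesgue measure. The map $g=\Psi\circ g_1$ is as required.
\end{proof}

\subsection{How to straighten a bi-Lipschitz map}

The next result will be used twice, first to obtain strong convergence and then to obtain PL maps. The treatment of the vertices follows~\cite{DP,HP}.

\begin{prop}\label{straighten}
For every $L$ there are $c,C>0$ with the following property. Let $h:U\to V$ be a locally bi-Lipschitz homeomorphism of bounded open sets, with $|Dh|,|Dh^{-1}|\leq L$. Consider a triangulation of a set $D\subseteq U$ with angles at least $1/L$ and $\diam T\leq c\dist(T,\partial U)$. Assume that either $D=U$, or $D$ is compact and $h$ is affine on the edges in $\partial D$. Then there is a PL homeomorphism $g:D\to h(D)$, equal to $h$ on the boundary edges, such that on each triangle $T$
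\[
|Dg|+|(Dg)^{-1}|\leq C\,,\qquad|g-h|\leq C\diam T\,,\qquad J_g=\avg_TJ_h\,.
\]
Moreover, let $\delta\leq c$, and assume that within $C$ steps of $T$ the map $h$ differs by at most $\delta\diam T$ from an affine map with derivative $A$. Then $\avg_T|Dg-A|\leq C\delta$.
\end{prop}

\begin{proof}
Let $d=\dist(x,\partial U)$. Lifting segments by $h^{-1}$ shows that $\B(h(x),d/L)\subseteq V$. So $h$ is $L$-bi-Lipschitz on $\B(x,d/L^2)$. For small $c$, all the estimates below take place in such disks.

\step{I}{The map on the edges.}
Choose $0<\theta\ll\rho\ll1$ depending only on $L$. For a vertex $v$, let $\lambda_v$ be the largest power of $2$ not exceeding $\rho$ times the shortest edge at $v$. Let $N_v$ be a closed block of $3\times3$ dyadic squares of side $\lambda_v$ whose central square contains $h(v)$.

Call an edge $e=vw$ \emph{straight} if $h$ differs on $e$ from its linear interpolation by at most $\theta|e|$. In this case let $g_1$ be the interpolation. Otherwise, let $\lambda_e$ be the largest power of $2$ not exceeding $\theta|e|$. The sides of the dyadic squares of side $\lambda_e$ which meet $h(e)$ form a connected graph. Take a shortest path in it from $N_v$ to $N_w$, and join its endpoints to $h(v)$ and $h(w)$ by segments. The resulting arc has at most $C$ segments, each of length at least $|e|/C$. Divide $e$ into as many equal parts, and let $g_1$ map them affinely onto these segments.

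We claim that $g_1$ is $C$-bi-Lipschitz on each $\partial T$. Non-consecutive segments of a lattice path are at least $\lambda_e$ apart, and all but the first and the last are at least $\lambda_e$ away from $N_v\cup N_w$. The block of the third vertex is far from $g_1(e)$, because $\rho\ll1$. Let now $e,e'$ be the two sides of $T$ at $v$. Outside the interiors of the blocks, $g_1(e)$ and $g_1(e')$ lie within $2\theta\diam T$ of $h(e)$ and $h(e')$, and at distance at least $\lambda_v$ from $h(v)$. Since $h$ is bi-Lipschitz and $\theta\ll\rho$, these parts are at least $\diam T/C$ apart. Inside $N_v$ the two arcs are segments from $h(v)$, which meet $\partial N_v$ at angles bounded from below. The claim follows.

Also, $h^{-1}(g_1(e))$ stays in a thin neighborhood of $e$, because $\rho\ll1$. So $g_1(\partial T)$ is positively oriented.

\step{II}{The map in the triangles.}
If the three sides of $T$ are straight, let $g_1$ be affine on $T$. For the other triangles we use compactness. Identify $T$ with a reference triangle and rescale the target. The boundary map is then $C$-bi-Lipschitz, and affine on each part of one of finitely many subdivisions. Up to translations, such maps form a compact family. Each of them has a PL extension by (P2). Keeping the images of the interior vertices fixed, the same triangulation gives uniformly bi-Lipschitz extensions of all nearby maps with the same subdivision.

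A finite covering thus provides $C$-bi-Lipschitz extensions, affine on triangulations taken from a finite list. By Remark~\ref{equalize} we can make the Jacobian constant on $T$. We have $|g_1-h|\leq C\diam T$ on $T$. So, if $c$ is small, $g_1$ is a homeomorphism of $D$ onto $h(D)$ by (P3).

\step{III}{The areas.}
For an oriented edge $e$ let $\Gamma(e)$ be the integral of $y_1\,dy_2$ along $g_1(e)$, minus the same integral along $h(e)$. The two arcs have the same endpoints, so an integration by parts gives $|\Gamma(e)|\leq C|e|\max_e|g_1-h|$. By Green's formula, $|g_1(T)|-|h(T)|$ is the sum of $\Gamma(e)$ over the sides of $T$. Moreover $\Gamma=0$ on the boundary edges. So Lemma~\ref{moser} applies to $m(T)=|h(T)|$ and $m'(T)=|g_1(T)|$, with flux $\Gamma$, and $g=g_1\circ\Psi$ has the three properties displayed in the statement.

Under the last assumption, all the edges near $T$ are straight. Hence $|Dg_1-A|\leq C\delta$ and $|\Gamma|\leq C\delta|T|$ near $T$, and we conclude by the last claim of Lemma~\ref{moser}.
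\end{proof}

\subsection{How to smooth a PL map}

Apart from the claim about area, the following lemma is a standard smoothing result; compare~\cite{IKO,MP}.

\begin{lemma}\label{smooth}
Let $g:\Omega\to\Delta$ be a PL homeomorphism. There is a locally bounded function $\Lambda$ on $\Omega$ with the following property. For every open set $N$ containing the edges, and every continuous $\delta:\Omega\to(0,\infty)$, there is a smooth diffeomorphism $\tilde g:\Omega\to\Delta$, equal to $g$ outside $N$, with $|\tilde g-g|\leq\delta$ and $|D\tilde g|+|(D\tilde g)^{-1}|\leq\Lambda$. If $J_g=1$, one can take $J_{\tilde g}=1$.
\end{lemma}

\begin{proof}
Assign a small number $w_v>0$ to each vertex $v$. Place an edge $e=vv'$ on the $x$-axis. Up to an affine map of the target, $g(x,y)=(x+ay_+,\,y+(b-1)y_+)$ on the two triangles at $e$, with $b>0$. Using a fixed cutoff, let $w(x)$ interpolate between $w_v$, on the first third of $e$, and $w_{v'}$, on the last third. Then $w,w',w''$ tend to $0$ with $w_v,w_{v'}$. Replace $y_+$ by $w\,\zeta(y/w)$, where $\zeta$ is smooth, $0\leq\zeta'\leq1$, and $\zeta(t)=t_+$ for $|t|\geq1$. The new derivative is
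\[
\begin{pmatrix}1&a\zeta'\\0&1+(b-1)\zeta'\end{pmatrix}+O(w')\,,
\]
which is bounded together with its inverse.

If $J_g=1$, then $b=1$, and we use instead the time-one map of the Hamiltonian $aw^2\xi(y/w)$, where $\xi$ is smooth and $\xi(t)=t_+^2/2$ for $|t|\geq1$. The Hessian is bounded independently of $w_v,w_{v'}$, so this map is uniformly bi-Lipschitz, and it preserves area. For small $w'$ it equals $g$ where $|y|\geq2w(x)$. Near $v$ it equals $g(x+k(y),y)$, where $k(y)=a(w_v\xi'(y/w_v)-y_+)$ has integral zero.

Choose $\rho_v$ large, depending only on $g$. If the numbers $w_v$ are small, the strips $\{|y|\leq2w\}$ are disjoint outside the disks $\B(v,\rho_vw_v)$. Near the circle $\partial\B(v,2\rho_vw_v)$, the modified map is a copy, rescaled by $w_v$, of a smooth embedding which does not depend on the numbers $w_v$. This fixed embedding extends to a diffeomorphism of the disk, by the smooth Schoenflies theorem and the connectedness of the group of orientation-preserving diffeomorphisms of the circle.

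If $J_g=1$, the image of the circle encloses the same area as the circle, because $\int k=0$. By Moser's theorem~\cite{Moser}, two area forms on a disk which have the same integral and agree near the boundary differ by a compactly supported diffeomorphism. So in this case the extension can be chosen area-preserving.

Rescaling the extensions, we obtain a smooth map $\tilde g$ with positive Jacobian, whose local derivative bounds do not depend on the numbers $w_v$. If these are small enough, the other properties hold as well, and $\tilde g$ is a diffeomorphism onto $\Delta$ by (P3).
\end{proof}

\subsection{The proof of the main results}

\begin{proof}[Proof of Theorems~\ref{main} and~\ref{main2}]
We prove the two theorems together. The \emph{error} of a homeomorphism $h:\Omega\to\Delta$ is
\[
\|Dh-Df\|_{L^p}+\|Dh^{-1}-Df^{-1}\|_{L^q}\qquad\text{or}\qquad\|Dh-Df\|_{L^p}+\|\varphi(J_h)-\varphi(J_f)\|_{L^1}\,,
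\]
for Theorem~\ref{main} and Theorem~\ref{main2} respectively. Given a continuous $\delta:\Omega\to(0,\infty)$, we will find maps with $|h-f|\leq\delta$ and arbitrarily small error.

This is enough. Indeed, for any continuous $\delta':\Delta\to(0,\infty)$, a small enough $\delta$ also forces $|h^{-1}-f^{-1}|\leq\delta'$, by the continuity of $f^{-1}$. Suitable $\delta$ and $\delta'$ then give the estimates in $L^p$, $L^q$ and $L^\infty$, and the boundary values. The claim to be proved for Theorem~\ref{main} is symmetric in $f$ and $f^{-1}$, so there we may assume $p\geq q$.

\step{I}{The maps $g_r$.}
Fix a scale $\sigma_0$ with $K\sigma_0\circ f\leq\delta/4$, where $K$ is as in~\eqref{rough}. For instance, take the largest $\frac1{100}$-Lipschitz minorant of $\min\{1,\delta\circ f^{-1}/(4K)\}$, extended by zero outside $\Delta$. For $r>0$ let $g_r$ be the map given by Proposition~\ref{rough1}, respectively Proposition~\ref{rough2}, for the scale $\sigma=\min\{r,\sigma_0\}$. We claim that there are functions $u_r,v_r,w_r$ such that, as $r\to0$,
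\begin{align}
|Dg_r|&\leq Ku_r\,,&u_r&\to|Df|\ \text{ in }L^p&&\text{if }p>1\,,\label{maj1}\\
|Dg_r^{-1}|&\leq Kv_r\,,&v_r&\to|Df^{-1}|\ \text{ in }L^q&&\text{for Theorem~\ref{main}}\,,\label{maj2}\\
\varphi(J_{g_r})&\leq w_r\,,&w_r&\to\varphi(J_f)\ \text{ in }L^1&&\text{for Theorem~\ref{main2}}\,.\label{maj3}
\end{align}
Notice that $\ell\to0$ locally uniformly as $r\to0$, because $f^{-1}$ is continuous. Let $u_r(x)$ be the mean of $|Df|$, extended by zero, on $\B(x,2\ell(x))$. Then~\eqref{maj1} follows from Lemma~\ref{osc}, the Lebesgue differentiation theorem and the maximal theorem.

Let $v_r(y)=\avg_{\B(y,\sigma(y))}|Df^{-1}|$. Since $\sigma$ is $\frac1{100}$-Lipschitz, these averaging operators are uniformly bounded on $L^q(\Delta)$, also for $q=1$. They converge to the identity on $C_c(\Delta)$, and this gives~\eqref{maj2}.

For $u\in L^1(\Omega)$, let $\Pi_ru$ be obtained by applying $\sum2^{-n-1}P^n$ to the function $T\mapsto\avg_Tu$. The operator $\Pi_r$ is positive, and it preserves constants and integrals. If $0\leq u\in C_c(\Omega)$, then $\Pi_ru\to u$ pointwise, and so in $L^1$ by Scheff\'e's lemma. By density, $\Pi_ru\to u$ in $L^1$ for every $u\in L^1$. Set $w_r=\Pi_r(\varphi(J_f))$. By (P1), either $j_0(T)=\avg_TJ_f$, or $j_0(T)\geq\avg_TJ_f$ and $\varphi$ is nonincreasing. In both cases Jensen's inequality gives $\varphi(j)\leq w_r$, which proves~\eqref{maj3}.

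\step{II}{The good squares.}
Take a compact set $E\subseteq\Omega_+$ on which $Df$ is continuous and $f$ is uniformly differentiable. For Theorem~\ref{main} we also require that the points of $f(E)$ be Lebesgue points of $Df^{-1}$, uniformly, with value $(Df\circ f^{-1})^{-1}$. By the theorems of Lusin and Egorov and by (P1), we can choose $E$ so that
\begin{equation}\label{tails}
\int_{\Omega\setminus E}|Df|^p\,,\qquad\int_{\Delta\setminus f(E)}|Df^{-1}|^q\,,\qquad\int_{\Omega\setminus E}\varphi(J_f)
\end{equation}
are as small as we wish. The second integral is considered only for Theorem~\ref{main}, and the third only for Theorem~\ref{main2}.

We claim that there is $L$, depending on $E$ but not on the integer $n$, with the following property. If $r$ is small enough depending on $n$, if $Q$ is a square of side $nr$ containing a point $x_0\in E$, and if $A=Df(x_0)$, then on $Q$
\begin{equation}\label{good}
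|g_r(x)-f(x_0)-A(x-x_0)|\leq Kr\,,\qquad|Dg_r|+|(Dg_r)^{-1}|\leq L\,.
\end{equation}
Indeed, for small $r$ we have $\sigma=r$ near $f(E)$. Within any fixed multiple of $r$ from $x_0$, the map $f$ differs from its linearization by $o(r)$, uniformly in $x_0$. Hence $\ell=\eta r/(2|A|)+o(r)$ on $Q$, and~\eqref{rough} gives the first estimate together with $|Dg_r|\leq K|A|$.

For Theorem~\ref{main}, the uniform Lebesgue property gives $v_r\leq|A^{-1}|+1$ on $g_r(Q)$, which bounds $(Dg_r)^{-1}$. For Theorem~\ref{main2}, the triangles $T$ meeting $Q$ have size $\approx r/|A|$, so $|f(T^\circ)|=(\det A+o(1))|T|$. Thus $J_{g_r}\geq j_0/2\geq\frac14\det A$, which bounds $|(Dg_r)^{-1}|=|Dg_r|/J_{g_r}$. Since $A$ and $A^{-1}$ are bounded on $E$, the claim is proved.

\step{III}{Straightening on the good squares.}
Let $c$ be the constant of Proposition~\ref{straighten}, and fix the standard triangulation of the open unit square associated with $c$ times the distance from the boundary. For each $n$ choose $r_n\leq n^{-2}$ so small that~\eqref{good} holds. Let $Z_n$ be the union of the closed squares of the grid of side $nr_n$ which meet $E$. In the interior of each such square $Q$, apply Proposition~\ref{straighten} to $g_{r_n}$, with a rescaled copy of the fixed triangulation. The new map has the same image as $g_{r_n}$, and tends to $g_{r_n}$ at $\partial Q$. Keeping $g_{r_n}$ elsewhere, we obtain a locally bi-Lipschitz homeomorphism $h_n:\Omega\to\Delta$.

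For each triangle $T$ of the fixed triangulation, \eqref{good} shows that the last assumption of Proposition~\ref{straighten} holds with a constant $C(T)/n$ in place of $\delta$, when $n$ is large. Since $Dh_n$ is bounded on $Q$, we deduce that $\avg_Q|Dh_n-A|\to0$ as $n\to\infty$, uniformly in $Q$. Recall that $E$ is compact and $Df$ is uniformly continuous on it. Therefore
\begin{equation}\label{summary}
|Z_n\setminus E|\to0\,,\qquad\int_E|Dh_n-Df|\to0\,,\qquad|Dh_n|+|(Dh_n)^{-1}|\leq C\ \text{ on }Z_n\,.
\end{equation}
Moreover $h_n\to f$ uniformly, and $|h_n-f|\leq\delta/2$ for large $n$.

\step{IV}{The error of $h_n$.}
Split $\Omega$ into $E$, $Z_n\setminus E$ and $\Omega\setminus Z_n$. By~\eqref{summary} and~\eqref{maj1}, if $p>1$ then
\[
\limsup_n\|Dh_n-Df\|_{L^p(\Omega)}\leq K\|Df\|_{L^p(\Omega\setminus E)}\,.
\]
For Theorem~\ref{main2}, \eqref{summary} and~\eqref{maj3} give in the same way
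\[
\limsup_n\|\varphi(J_{h_n})-\varphi(J_f)\|_{L^1(\Omega)}\leq2\|\varphi(J_f)\|_{L^1(\Omega\setminus E)}\,.
\]

Consider now the inverses in Theorem~\ref{main}. The sets $Z_n'=h_n(Z_n)$ lie in shrinking neighborhoods of the compact set $f(E)$, and $|Z_n'|\to\int_EJ_f=|f(E)|$. So the symmetric difference of $Z'_n$ and $f(E)$ has measure tending to $0$. Let $M$ be a bounded continuous matrix field on $\R^2$ which equals $Df^{-1}$ on $f(E)$. By~\eqref{summary},
\[
\int_{Z'_n}|Dh_n^{-1}-M|^q=\int_{Z_n}|(Dh_n)^{-1}-M\circ h_n|^qJ_{h_n}\to0\,,\qquad\int_{Z_n'}|M-Df^{-1}|^q\to0\,.
\]
Outside $Z'_n$ we use~\eqref{maj2}, and we obtain
\[
\limsup_n\|Dh_n^{-1}-Df^{-1}\|_{L^q(\Delta)}\leq K\|Df^{-1}\|_{L^q(\Delta\setminus f(E))}\,.
\]
In the remaining case $p=q=1$ we argue as in~\cite{P}, and replace~\eqref{maj1} by
\[
\int_{\Omega\setminus Z_n}|Dh_n|=\int_{\Delta\setminus Z_n'}|Dh_n^{-1}|\leq K\int_{\Delta\setminus f(E)}|Df^{-1}|+o(1)\,.
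\]
The constants in these bounds do not depend on $E$. By~\eqref{tails}, we can therefore choose $E$ and then $n$ so that $h=h_n$ has arbitrarily small error.

\step{V}{The PL approximation.}
Let $D_0$ be the union of the polygons $R_H$ which meet $Z_n$, and let $D_1,D_2,\dots$ be the other polygons $R_H$. The map $h$ is piecewise linear on each $\partial D_i$, and bi-Lipschitz on a neighborhood of $D_i$. Triangulate $D_i$ so that $h$ is affine on the boundary edges, and divide each triangle into $k^2$ congruent ones.

For large $k$, Proposition~\ref{straighten} gives PL homeomorphisms $h^k:D_i\to h(D_i)$, equal to $h$ on $\partial D_i$. They converge uniformly to $h$, with $|Dh^k|+|(Dh^k)^{-1}|$ bounded independently of $k$. Let $T_k(x)$ be a triangle containing $x$. At every point $x$ of differentiability of $h$, the last claim of the proposition gives $\avg_{T_k(x)}|Dh^k-Dh(x)|\to0$. Also $\avg_{T_k(x)}|Dh-Dh(x)|\to0$ for a.e.\ $x$. Integrating in $x$, we find $Dh^k\to Dh$ in $L^1(D_i)$.

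Thanks to the uniform bounds, as in Step~IV we get $Dh^k\to Dh$ in $L^p(D_i)$, $D(h^k)^{-1}\to Dh^{-1}$ in $L^q(h(D_i))$, and $\varphi(J_{h^k})\to\varphi(J_h)$ in $L^1(D_i)$. Choosing $k$ large for each $i$, with summable errors, we obtain a PL homeomorphism $g:\Omega\to\Delta$ with $|g-f|\leq3\delta/4$ and arbitrarily small error.

\step{VI}{Conclusion.}
Apply Lemma~\ref{smooth} to $g$, with $\delta/4$ in place of $\delta$. Since $\tilde g(N)=g(N)$, a change of variables shows that the integrals of $|D\tilde g-Dg|^p$, $|D\tilde g^{-1}-Dg^{-1}|^q$ and $|\varphi(J_{\tilde g})-\varphi(J_g)|$ are bounded by the integral over $N$ of a locally bounded function which does not depend on $N$. The edges form a null set, so we can choose $N$ making this integral arbitrarily small. This gives the smooth approximation.

Finally, suppose that $f$ preserves area in Theorem~\ref{main2}. Then $J_{g_r}=j=1$. This property is kept by Proposition~\ref{straighten} and by Lemma~\ref{smooth}, so both approximations preserve area.
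\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
For the second form of $W_0$, Theorem~\ref{main2} gives diffeomorphisms $f_k\to f$ in $W^{1,p}$ with $W_0(Df_k)\to W_0(Df)$ in $L^1$. For the first form, (P1) gives $f^{-1}\in W^{1,1}_{\rm loc}$ and
\[
\int_\Delta|Df^{-1}|^q=\int_\Omega\frac{|Df|^q}{J_f^{q-1}}<\infty\,.
\]
So Theorem~\ref{main} applies. The same identity holds for the approximating maps $f_k$, hence $\int W_0(Df_k)\to\int W_0(Df)$. In both cases we pass to a subsequence with $Df_k\to Df$ a.e. Then $W_0(Df_k)\to W_0(Df)$ in $L^1$ by Scheff\'e's lemma, and we conclude by the generalized dominated convergence theorem.
\end{proof}

\end{document}
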